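\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theoremIntro}{Theorem}
\renewcommand{\thetheoremIntro}{\Alph{theoremIntro}}
\newtheorem{lemmaIntro}[theoremIntro]{Lemma}
\newtheorem{corollaryIntro}[theoremIntro]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathfrak T}
\newcommand{\PS}{\mathfrak P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\diag}{diag}

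\title[Cocompactness of degenerations of convex projective structures]{A uniform Morse lemma and cocompactness of degenerations of convex projective structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed convex real projective manifold with hyperbolic fundamental group $\Gamma$. Flamm and Parreau showed that closed ideal points of the space of convex projective structures on $M$ give actions on non-Archimedean Hilbert geometries without global fixed point. We prove that every ideal point preserves a canonical open properly convex set which is covered by the translates of one polytope, and whose Hilbert metric space is Gromov hyperbolic. We also prove a converse: over any real closed field, limits of convex projective holonomies are exactly the irreducible representations that satisfy a convex version of the Morse lemma. There is no restriction on the dimension or on the systole. As an application, the hyperbolicity constant of a real Hilbert geometry divided by $\Gamma$ is at most linear in the displacement of the generators, and rescaled length spectra converge uniformly.
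\end{abstract}

\maketitle

\section{Introduction}

A convex real projective structure presents a manifold as the quotient of a Hilbert geometry by a discrete group. When such structures degenerate, their holonomies give rise to representations over non-Archimedean real closed fields. This point of view goes back to Brumfiel \cite{Bru} for hyperbolic surfaces. For convex projective manifolds it was pursued by Alessandrini \cite{Ale} and proposed by Cooper and Delp (see the introduction of \cite{FP}). Its general framework is the real spectrum compactification of character varieties \cite{BIPP}.

Flamm and Parreau proved that ultralimits of rescaled real Hilbert geometries are Hilbert geometries over a Robinson field \cite[Theorem~A]{FP}. For a closed manifold $M$ with hyperbolic fundamental group, they deduced that each closed ideal point of the space $\PS(M)$ of convex projective structures gives an action on such a geometry without global fixed point \cite[Theorem~B]{FP}. The aim of this article is to determine which representations occur, and to describe the large-scale geometry of these actions.

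For surfaces much is known, thanks to the cyclic order on the boundary of the group. The limiting representations are characterized by positivity \cite{Fla,FTWZ}, their length functions come from geodesic currents \cite{BIPP2,Rei2}, and cocompact models have been found in many cases \cite{Par,Rei1}. In higher dimension, the finer results that we know of concern special families, such as simplicial reflection groups \cite{Nie}.

\subsection{Morse vectors and cocompactness}
Throughout, $M$ is a closed connected oriented manifold of dimension $d-1\geq 2$ which admits a convex real projective structure, and $\Gamma=\pi_1(M)$ is hyperbolic. We fix a finite symmetric generating set $S$, with word length $|\cdot|$ and balls $B_r=\{g\in\Gamma : |g|\leq r\}$.

Let $\T$ be the set of discrete faithful representations $\rho\colon\Gamma\to\SL(d,\R)$ which preserve an open properly convex cone $\Cc_\rho$ and act cocompactly on $\Omega_\rho=\PP(\Cc_\rho)$. It is semi-algebraic over $\mathbb Q$, so it has an extension $\T_\F\subset\Hom(\Gamma,\SL(d,\F))$ to any real closed field $\F$. The elements of $\T_\F$, for $\F\supset\R$, represent the points of the real spectrum compactification of $\T$ modulo conjugation \cite{BIPP}. In particular every ideal point of $\PS(M)$, closed or not, is represented by such an element.

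Given $\rho\colon\Gamma\to\SL(d,\F)$ and $x\in\F^d$, we write $gx$ for $\rho(g)x$ and set
\[
K_r(x)=\Big\{\sum_{g\in B_r}t_g\,gx \;:\; t_g\in\F_{\geq0}\text{ not all zero}\Big\},\qquad K(x)=\bigcup_{r}K_r(x).
\]
When $0\notin K_r(x)$, we denote by $P_r(x)$ the polytope $\PP(K_r(x))$.

\begin{definition}[Morse vector]
Let $R\geq1$ be an integer. A vector $x\in\F^d$ is \emph{$R$-Morse} for $\rho$ if
\begin{enumerate}[label=(M\arabic*)]
\item some linear form is positive on the orbit $\Gamma x$;
\item $x$ lies in the interior of $K_R(x)$;
\item the segment $[ax,bx]$ meets $K_R(x)$ whenever a word geodesic from $a$ to $b$ passes through $1$.
\end{enumerate}
It is \emph{Morse} if it is $R$-Morse for some $R$.
\end{definition}

\begin{theoremIntro}[Section~\ref{ss:proofA}]\label{thm:A}
There is an integer $R$, depending only on $(\Gamma,S)$, with the following property. For every real closed field $\F$ and every $\rho\colon\Gamma\to\SL(d,\F)$, the following are equivalent:
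\begin{enumerate}
\item $\rho$ belongs to $\T_\F$;
\item $\rho$ is irreducible and has a Morse vector.
\end{enumerate}
In this case $\rho$ preserves a canonical non-empty open properly convex set $\Omega_\rho\subset\PP(\F^d)$, which has no proper non-empty invariant convex subset, and there is an $R$-Morse vector $x$ such that
\[\Omega_\rho=\bigcup_{g\in\Gamma}g\,P_R(x).\]
\end{theoremIntro}

For $\F=\R$ the set $\Omega_\rho$ is the usual divisible convex set, and the content of the last assertion is that $R$ does not depend on $\rho$. The key to this uniformity is a counting estimate.

\begin{lemmaIntro}[Polynomial counting, Lemma~\ref{lem:count} and Section~\ref{ss:proofA}]\label{lem:B}
There is $N$, depending only on $(\Gamma,S)$, such that the vector $x$ in Theorem~\ref{thm:A} can be chosen with the following property. For $r\geq2$, every projective line meets $gP_R(x)$ for at most $r^N$ elements $g\in B_r$.
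\end{lemmaIntro}

For a real representation, the Margulis lemma bounds this count by a polynomial in $r$ and in the displacement of the generators. The displacement is unbounded on $\T$. However, the count is determined by the signs of polynomials of degree $O(r)$ in a fixed number of variables. By effective real algebraic geometry \cite{BR}, it is therefore also attained by a representation whose displacement is polynomial in $r$. Next, a degree argument shows that the translates which meet a line connect its two endpoints in the Floyd compactification of $\Gamma$. A set of polynomial growth can do this only by passing close to the word geodesic, and this leads to (M3).

The implication (2)$\Rightarrow$(1) is a local-to-global principle. This principle and our terminology are modelled on the Morse actions of Kapovich, Leeb and Porti \cite{KLP}, although neither a regularity nor a quasi-isometry condition appears here.

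\subsection{The Hilbert metric space of a degeneration}
Suppose that $\F$ carries a non-trivial non-Archimedean absolute value $|\cdot|$ compatible with its order. As in \cite{FP}, an open properly convex set $\Omega$ has a Hilbert pseudo-distance $d_\Omega$, and $X_\Omega$ denotes the quotient metric space. Gromov hyperbolicity always refers to the four-point condition.

\begin{theoremIntro}[Section~\ref{ss:proofC}]\label{thm:C}
Let $\rho\in\T_\F$ and $\Omega=\Omega_\rho$.
\begin{enumerate}
\item The space $X_\Omega$ is Gromov hyperbolic. The group $\Gamma$ acts cocompactly on its completion, and on $X_\Omega$ itself if the value group is $\R$.
\item For every $o\in\Omega$ there is a constant $C$ such that
\[d_\Omega(ao,ko)+d_\Omega(ko,bo)\leq d_\Omega(ao,bo)+C\]
whenever $k$ lies on a word geodesic from $a$ to $b$.
\item Let $\gamma\neq1$, and let $\mu_1$ and $\mu_d$ be the eigenvalues of $\rho(\gamma)$ of largest and smallest modulus. The projective line through the two corresponding fixed points meets $\Omega$. The translation length of $\gamma$ on $X_\Omega$ is attained on this line and equals $\log|\mu_1/\mu_d|$.
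\end{enumerate}
\end{theoremIntro}

A closed ideal point is represented over a minimal field, and some $\gamma$ then satisfies $|\mu_1|>|\mu_d|$ by \cite[Theorem~1.2]{BIPP}. So (3) recovers the absence of a global fixed point, without passing to a Robinson field. Property (2) is known for trees as bounded backtracking \cite{GJLL}. It places the orbit pseudo-metric of a closed ideal point in the class studied by Cantrell and Reyes, so its length function extends continuously to geodesic currents by \cite[Theorem~1.7]{CR}.

\subsection{Uniform estimates for real structures}
For $\rho\in\T$ and $o\in\Omega_\rho$, let
\[\lambda(\rho,o)=\max_{s\in S}d_{\Omega_\rho}(o,so).\]
Benoist \cite{Ben1} proved that each $\Omega_\rho$ is Gromov hyperbolic. We bound the constant on all of $\T$.

\begin{theoremIntro}[Section~\ref{ss:proofD}]\label{thm:D}
There is a constant $C$, depending only on $(\Gamma,S)$, such that the following holds for all $\rho\in\T$ and $o\in\Omega=\Omega_\rho$. The space $(\Omega,d_\Omega)$ is $C\lambda(\rho,o)$-hyperbolic, and
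\[d_\Omega(ao,ko)+d_\Omega(ko,bo)\leq d_\Omega(ao,bo)+C\lambda(\rho,o)\]
whenever $k$ lies on a word geodesic from $a$ to $b$.
\end{theoremIntro}

The linear bound on the hyperbolicity constant is optimal (Example~\ref{ex:sharp}). Write $\ell_\rho(\gamma)$ for the translation length of $\gamma$ on $\Omega_\rho$.

\begin{corollaryIntro}[Section~\ref{ss:proofE}]\label{cor:E}
Let $\rho_n\in\T$, $o_n\in\Omega_n=\Omega_{\rho_n}$ and $\lambda_n>0$ be such that $\lambda(\rho_n,o_n)/\lambda_n$ is bounded.
\begin{enumerate}
\item Every ultralimit of $(\Omega_n,d_{\Omega_n}/\lambda_n,o_n)$ is Gromov hyperbolic.
\item Let $f_n(g)$ be either $d_{\Omega_n}(o_n,go_n)/\lambda_n$ or $\ell_{\rho_n}(g)/\lambda_n$. If $f_n\to f$ pointwise on $\Gamma$, then $\sup_{g\neq1}|f_n(g)-f(g)|/|g|\to0$.
\end{enumerate}
\end{corollaryIntro}

We do not claim that the sets $\Omega_\rho$ are well-bordered in the sense of \cite{FP}. But by \cite[Theorem~A]{FP}, part (1) applies to the well-bordered sets constructed in \cite[Theorem~B]{FP}, so their Hilbert metric spaces are Gromov hyperbolic as well.

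\subsection{What remains open}
To regard $\Omega_\rho/\Gamma$ as a closed projective manifold over $\F$, one would also want each polytope in $\Omega_\rho$ to meet only finitely many of its translates. We neither prove nor disprove this. Lemma~\ref{lem:B} shows only that the set of translates containing a given point has polynomial growth in $\Gamma$.

\subsection{Structure of the paper}
Section~\ref{s:prelim} collects the background. In Section~\ref{s:lines} we prove the counting estimate and a uniform Morse lemma for lines, over $\R$. Section~\ref{s:vectors} constructs Morse vectors and proves Theorem~\ref{thm:A}. The metric statements are derived in Section~\ref{s:metric}.

\section{Preliminaries}\label{s:prelim}

Constants may always depend on $(\Gamma,S)$. Unless we say otherwise, they do not depend on $\rho$ or on the field.

\subsection{Hyperbolic groups}
The group $\Gamma$ is torsion-free and non-elementary. A word geodesic is a geodesic sequence of vertices of the Cayley graph, and $[a,b]$ denotes one from $a$ to $b$. Fix an integer $\delta\geq1$ such that geodesic triangles, possibly with ideal vertices, are $\delta$-thin. Geodesic quadrilaterals are then $2\delta$-thin. We use the following standard facts \cite{BH,CDP}.
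\begin{enumerate}[label=(H\arabic*)]
\item Virtually nilpotent subgroups of $\Gamma$ are cyclic, and there is $\tau_0>0$ with $|\gamma^n|\geq\tau_0|n|$ for all $\gamma\neq1$ and $n\in\mathbb Z$. Hence a coset of a cyclic subgroup has at most $1+4r/\tau_0$ elements in $B_r$.
\item There are $\varepsilon>0$ and a metric $\sigma$ on the compact space $\Gamma\cup\partial\Gamma$ such that $\sigma(g,gs)\leq e^{-\varepsilon|g|}$ for all $g\in\Gamma$ and $s\in S$. This is a Floyd metric, see \cite{Flo} and \cite[Chapter~11]{CDP}. For every $t$ there is $\eta>0$ such that the endpoints of any bi-infinite geodesic meeting $B_t$ are at $\sigma$-distance at least $\eta$.
\item The action on $\partial\Gamma$ is minimal, and every element of $\Gamma$ lies on a bi-infinite geodesic.
\end{enumerate}
We write $\partial_0\Gamma$ for the set of attracting fixed points $\gamma^+$ of elements $\gamma\neq1$.

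\subsection{Convex cones and the Hilbert metric}
We use the following form of Farkas' lemma, valid over any ordered field, and call it \emph{separation}. If two finite sets of vectors lie in a common open half-space and generate cones that meet only at $0$, then some linear form is positive on the first set and negative on the second. So in the presence of (M1), condition (M3) is equivalent to
\begin{enumerate}
\item[(M3$'$)] if $1\in[a,b]$, then every linear form that is positive at $ax$ and at $bx$ is positive somewhere on $K_R(x)$.
\end{enumerate}

Let $\Cc$ be an open properly convex cone over an ordered valued field, and $\Omega=\PP(\Cc)$. We allow vectors as arguments of $d_\Omega$. The definition in \cite[\S3]{FP} reads
\[
d_\Omega(v,w)=\log\beta(v,w)+\log\beta(w,v),\qquad \beta(v,w)=\sup_\varphi|\varphi(v)/\varphi(w)|,
\]
where $\varphi$ ranges over the linear forms that are positive on $\Cc$. This pseudo-distance is finite and additive on segments. Over $\R$ its balls are convex. Moreover $\beta(v,w)=\min\{t : v\leq tw\}$ over $\R$, where $v\leq w$ means $w-v\in\overline\Cc$.

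\begin{lemma}[Covering polytopes]\label{lem:cover}
Let $v_1,\dots,v_n\in\Cc$, and let $P\subset\Omega$ be the polytope that they span.
\begin{enumerate}
\item Suppose that $\F=\R$ and $d_\Omega(v_1,v_i)\leq D$ for all $i$, where $D\geq1$. For $0<\eta\leq1$, the polytope $P$ is covered by $c(n,\eta)D^n$ balls of radius $\eta$.
\item If $\F$ is non-Archimedean, the image of $P$ in $X_\Omega$ is totally bounded. It is compact if the value group $\Lambda$ is $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write a point of $P$ as $v=\sum t_iv_i$ with $t_i\geq0$ and $\max t_i=1$.

(1) We may assume $v_1\leq v_i\leq e^Dv_1$, so that $v_i\leq e^Dv$. Let $J$ be the least integer with $(1+\eta/2)^{-J}\leq\eta e^{-D}/(2n)$. Round each $t_i$ up to the nearest number of the form $(1+\eta/2)^{-j}$ with $0\leq j\leq J$. The resulting vector $v'$ satisfies $v\leq v'\leq(1+\eta)v$, and there are at most $(J+1)^n$ such vectors.

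(2) For $\varphi$ positive on $\Cc$ we have $|\varphi(v)|=\max_i|t_i||\varphi(v_i)|$. Choose $t\in\F$ with $0<t<1$ and $|t|\,\beta(v_i,v_j)\leq1$ for all $i,j$. Replacing each $t_i$ by $\max(t_i,t)$ does not change $|\varphi(v)|$. So the image of $P$ is a $2$-Lipschitz image of $(\Lambda\cap[\log|t|,0])^n$ with the supremum metric.
\end{proof}

\subsection{Divisible convex sets}
The set $\T$ is invariant under conjugation by $\GL(d,\R)$. By theorems of Koszul and Benoist, it is a union of connected components of $\Hom(\Gamma,\SL(d,\R))$, see \cite{Ben3}. Every $\rho\in\T$ is irreducible \cite{Vey}. By \cite{Ben1}:
\begin{itemize}
\item $\Omega_\rho$ is strictly convex, and the orbit maps $\Gamma\to\Omega_\rho$ extend continuously by an equivariant homeomorphism $\xi=\xi_\rho\colon\partial\Gamma\to\partial\Omega_\rho$;
\item for $\gamma\neq1$, the element $\rho(\gamma)$ has a unique eigenvalue of largest modulus, which is simple and positive, with eigenline $\xi(\gamma^+)$;
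\item the complementary invariant hyperplane $H_\gamma$ meets $\overline{\Omega_\rho}$ only at $\xi(\gamma^-)$.
\end{itemize}
The Margulis lemma for Hilbert geometries \cite{CLT,CM} gives $\mu=\mu(d)\in(0,1]$ such that, for all $\rho\in\T$ and $y\in\Omega_\rho$, the elements moving $y$ by at most $\mu$ generate a virtually nilpotent group. By (H1) this group is cyclic.

For a finite set $A\subset\partial_0\Gamma$, let $\Pi_\rho(A)$ be the convex hull of $\xi_\rho(A)$ in $\overline{\Omega_\rho}$. Fix $c_0\in\partial_0\Gamma$ and let $A_0=B_{d-1}c_0$. The span of $\xi_\rho(B_jc_0)$ grows strictly with $j$ until it is invariant. Hence $\Pi_\rho(A_0)$ has non-empty interior for every $\rho\in\T$.

\subsection{Real algebraic geometry}
We refer to \cite{BCR}. A set is \emph{definable} if it is given by a first-order formula of ordered fields without parameters. By quantifier elimination, it is then a Boolean combination of sign conditions on finitely many integer polynomials. By the Tarski--Seidenberg \emph{transfer principle}, a first-order sentence that is true over $\R$ is true over every real closed field.

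We identify $\rho$ with the tuple $(\rho(s))_{s\in S}$. Connected components of definable sets are definable, so $\T$ is definable. For a fixed $\gamma\neq1$, the point $\xi_\rho(\gamma^+)$ and the hyperplane $H_\gamma$ are definable functions of $\rho\in\T$. If $\gamma^-\notin A$, then $\Pi_\rho(A)$ is the convex hull of $\xi_\rho(A)$ in the affine chart complementary to $H_\gamma$. So the relation $\PP(x)\in\Pi_\rho(A)$ is definable. The same formulas define these objects for $\rho\in\T_\F$.

\begin{theorem}[Small solutions, {\cite[Theorem~4 and Remark~1]{BR}}]\label{thm:small}
For every $n$ there is $\kappa$ with the following property. Consider a finite system of polynomial equations and inequalities in $n$ variables, of degree at most $D$, with integer coefficients of absolute value at most $2^\tau$, where $D,\tau\geq2$. If the system has a real solution, then it has one of norm at most $2^{\tau D^\kappa}$.
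\end{theorem}

Bounds of this form go back to Grigoriev--Vorobjov and Renegar, see \cite{BR}. It is enough to know the statement for weak inequalities, since all strict inequalities $p>0$ can be replaced by $w^2p\geq1$ with a single new variable $w$.

\section{A uniform Morse lemma for lines}\label{s:lines}

In this section $\F=\R$. Given $r_0\geq1$, a representation $\rho\in\T$, a vector $x\in\Cc_\rho$ and a projective line $L$, we set
\[E(\rho,x,L)=\{g\in\Gamma : gP_{r_0}(x)\cap L\neq\emptyset\}.\]

\subsection{Counting the translates that meet a line}

\begin{lemma}\label{lem:margulis}
For every $r_0$ there is $c$ such that, whenever $\lambda\geq\max(1,\lambda(\rho,x))$ and $r\geq1$,
\[\#\big(E(\rho,x,L)\cap B_r\big)\leq c\,r^2\lambda^{1+\#B_{r_0}}.\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover}, the polytope $P=P_{r_0}(x)$ is a union of $O(\lambda^{\#B_{r_0}})$ sets $Y$ of diameter at most $\mu/2$. For $g\in B_r$, the polytope $gP$ lies in the ball of radius $(r+r_0)\lambda$ about $x$. The intersection of $L$ with this ball is a geodesic segment, so it is a union of $O(r\lambda)$ sets $Y'$ of diameter at most $\mu/2$.

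Every $g\in E(\rho,x,L)\cap B_r$ satisfies $gY\cap Y'\neq\emptyset$ for some pair $(Y,Y')$. Fix such a pair, such a $g$, and $y\in Y$ with $gy\in Y'$. If $g'y'\in Y'$ for some $y'\in Y$, then
\[d_{\Omega_\rho}(g'y,gy)\leq d_{\Omega_\rho}(g'y,g'y')+d_{\Omega_\rho}(g'y',gy)\leq\mu.\]
By the Margulis lemma, all such $g'$ lie in one coset of a cyclic group. By (H1), at most $O(r)$ of them belong to $B_r$.
\end{proof}

We now remove the dependence on $\lambda$.

\begin{lemma}[Polynomial counting]\label{lem:count}
For every $r_0$ and every finite $A\subset\partial_0\Gamma$ there is $N$ such that
\[\#\big(E(\rho,x,L)\cap B_r\big)\leq r^N\]
for all $r\geq2$, all $\rho\in\T$, all $x\in\Cc_\rho$ with $\PP(x)\in\Int\Pi_\rho(A)$, and all lines $L$.
\end{lemma}

\begin{proof}
Let $Z\subset\T$ be the definable set of representations $\rho$ for which $\Pi_\rho(A)$ contains the standard simplex, and let $\one=(1,\dots,1)$. The vector $x$ is the sum of a basis that spans a simplex inside $\Pi_\rho(A)$. After conjugating, we may therefore assume that $\rho\in Z$ and $x=\one$.

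For any $\rho'\in Z$, choose the sign of $\Cc_{\rho'}$ so that its closure contains the positive orthant. Then $h\one\leq\|h\|_\infty\one$ for every matrix $h$, where $\|\cdot\|_\infty$ is the $\ell^\infty$ operator norm. Hence
\begin{equation}\label{eq:orthant}
d_{\Omega_{\rho'}}(\one,\rho'(s)\one)\leq\log\|\rho'(s)\|_\infty+\log\|\rho'(s^{-1})\|_\infty .
\end{equation}

Represent $L$ by two independent vectors $u,v$. Consider the following condition on $(h,\rho,u,v)$, where $h$ is a $d\times d$ matrix: $\rho$ lies in $Z$, the vectors $u,v$ are independent, and $hK_{r_0}(\one)$ meets their span. This condition is definable. So it is decided by the signs of a finite family of integer polynomials, which depends only on $A$ and $r_0$.

For each $g\in B_r$ choose a word $g=s_1\cdots s_j$ with $j\leq r$, and substitute $h=\rho(s_1)\cdots\rho(s_j)$ into these polynomials. This gives finitely many integer polynomials in $(\rho,u,v)$, of degree $O(r)$ and with coefficients bounded by $2^{O(r)}$. Add the fixed polynomials that define $Z$ and the independence of $u,v$. The number of variables is $d^2\,\#S+2d$, which does not depend on $r$.

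By Theorem~\ref{thm:small}, the signs that all these polynomials take at $(\rho,u,v)$ are also taken at a point $(\rho',u',v')$ of norm at most $\exp(r^{N_1})$, where $N_1=N_1(A,r_0)$. Thus $\rho'\in Z$, the vectors $u',v'$ span a projective line $L'$, and
\[E(\rho,\one,L)\cap B_r=E(\rho',\one,L')\cap B_r .\]
By \eqref{eq:orthant} we have $\lambda(\rho',\one)=O(r^{N_1})$. Lemma~\ref{lem:margulis}, applied to $\rho'$, gives the claim.
\end{proof}

\subsection{Lines pass near word geodesics}

\begin{proposition}[Morse lemma for lines]\label{prop:lines}
For every finite $A\subset\partial_0\Gamma$ and every $\eta>0$ there is $R$ with the following property. Let $\rho\in\T$, let $x\in\Cc_\rho$ with $\PP(x)\in\Int\Pi_\rho(A)$, and let $c,c'\in\partial\Gamma$ with $\sigma(c,c')\geq\eta$. Then the line $L$ through $\xi_\rho(c)$ and $\xi_\rho(c')$ meets $P_R(x)$.
\end{proposition}

\begin{proof}
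Fix once and for all $\rho_0\in\T$, with domain $\Omega_0$ and boundary map $\xi_0$. Choose a continuous compactly supported function $\chi\geq0$ on $\Omega_0$ with $\sum_g\chi(g^{-1}p)=1$ for all $p$. Choose $r_0\geq1$ such that $\chi(g^{-1}p)\chi(h^{-1}p)>0$ implies $|g^{-1}h|\leq r_0$. Define
\[
f(p)=\PP\Big(\sum_g\chi(g^{-1}p)\,\rho(g)x\Big)\in\Omega_\rho,\qquad
\theta(p)=\sum_g\chi(g^{-1}p)\,\sigma(c,g)\in\R .
\]
Put $c_1=r_0e^{\varepsilon r_0}$. If $\chi(g^{-1}p)>0$, then by (H2)
\begin{equation}\label{eq:local}
f(p)\in gP_{r_0}(x)\quad\text{and}\quad|\theta(p)-\sigma(c,g)|\leq c_1e^{-\varepsilon|g|}.
\end{equation}
When $p$ tends to $\xi_0(b)$ with $b\in\partial\Gamma$, the elements $g$ with $\chi(g^{-1}p)>0$ tend to $b$, because $\Omega_0$ is strictly convex. So $f$ and $\theta$ extend continuously to the closed ball $\overline{\Omega_0}$, with $f(\xi_0(b))=\xi_\rho(b)$ and $\theta(\xi_0(b))=\sigma(c,b)$.

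Let $0<t<\sigma(c,c')$. We claim that some $p\in\Omega_0$ satisfies $f(p)\in L$ and $\theta(p)=t$. Choose an affine chart $\R^{d-2}\times\R$ containing $\overline{\Omega_\rho}$ in which $\xi_\rho(c)=(0,-1)$ and $\xi_\rho(c')=(0,1)$, and write $f=(f_1,f_2)$. By strict convexity the origin lies in $\Omega_\rho$, so $f\colon\partial\Omega_0\to\R^{d-1}\setminus\{0\}$ has degree $\pm1$. On $\partial\Omega_0$ the function $f_1$ vanishes only at $\xi_0(c)$ and $\xi_0(c')$. At each of these points, $f_2$ and $\theta-t$ have the same non-zero sign. Hence the linear homotopy from $f$ to $(f_1,\theta-t)$ has no zero on $\partial\Omega_0$. It follows that $(f_1,\theta-t)$ vanishes somewhere in $\Omega_0$, which proves the claim.

Let $E=E(\rho,x,L)$. By the claim and \eqref{eq:local}, the intervals with centre $\sigma(c,g)$ and radius $c_1e^{-\varepsilon|g|}$, for $g\in E$, cover $(0,\sigma(c,c'))$. If $E\cap B_{r_1}=\emptyset$ for some $r_1\geq1$, then Lemma~\ref{lem:count} gives
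\[
\eta\leq2c_1\sum_{g\in E}e^{-\varepsilon|g|}\leq2c_1\sum_{r>r_1}r^Ne^{-\varepsilon r}.
\]
This fails for some $r_1=r_1(A,\eta)$. So $L$ meets $P_{r_0+r_1}(x)$.
\end{proof}

For a linear form $\psi$, let $\Pos(\psi)$ be the set of $c\in\partial\Gamma$ such that $\psi$ is positive on the ray of $\overline{\Cc_\rho}$ over $\xi_\rho(c)$. We will use the proposition in the following form:
\begin{equation}\label{eq:cap}
c,c'\in\Pos(\psi),\ \sigma(c,c')\geq\eta\quad\Longrightarrow\quad\psi>0\text{ somewhere on }K_R(x).
\end{equation}

\section{Morse vectors}\label{s:vectors}

\subsection{Radon points}
To pass from lines to segments we need a well-placed base point.

\begin{definition}[Radon point]
Let $A,A'\subset\partial_0\Gamma$ be disjoint non-empty finite sets. A \emph{Radon point} of $\rho$ of type $(A,A')$ is a point of $\Pi_\rho(A)\cap\Pi_\rho(A')$.
\end{definition}

Fix $d+1$ points of $\partial_0\Gamma$. By Radon's theorem, every $\rho\in\T$ has a Radon point whose type is one of the finitely many partitions of this set. We call such a Radon point \emph{standard}. Radon points lie in $\Omega_\rho$, since the points of $\partial\Omega_\rho$ are extreme and $\xi_\rho$ is injective.

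\begin{proposition}\label{prop:radon}
Fix a type $(A,A')$. The following statements hold uniformly over all $\rho\in\T$ and all $x\in\Cc_\rho$ that lift a Radon point of this type.
\begin{enumerate}
\item For every finite $A_1\subset\partial_0\Gamma$ there is $R_1$ such that $x\in\Int K_{R_1}(y)$ for all $y\in\Cc_\rho$ with $\PP(y)\in\Int\Pi_\rho(A_1)$.
\item There is a finite $A_2\subset\partial_0\Gamma$ such that $P_r(x)\subset\Int\Pi_\rho(B_rA_2)$ for all $r\geq0$.
\item There is $R$ such that $x$ is $R$-Morse.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $R_1$ be given by Proposition~\ref{prop:lines} for $A_1$ and $\eta=\sigma(A,A')/2$. If $x\notin\Int K_{R_1}(y)$, there is a form $\psi\neq0$ with $\psi(x)\geq0$ and $\psi\leq0$ on $K_{R_1}(y)$. Since $\Cc_\rho$ is open, $\psi$ is positive somewhere on it. Since $\PP(x)$ is a Radon point, $\psi$ is non-negative over $\xi(c)$ and over $\xi(c')$ for some $c\in A$ and $c'\in A'$.

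By convexity, $\psi$ is positive over points of $\Omega_\rho$ arbitrarily close to $\xi(c)$. By strict convexity, the convex hull of any neighbourhood of $\xi(c)$ in $\partial\Omega_\rho$ is a neighbourhood of $\xi(c)$ in $\overline{\Omega_\rho}$. So $c$ lies in the closure of $\Pos(\psi)$, and so does $c'$. This contradicts \eqref{eq:cap}.

(2) Apply (1) with $A_1=A_0$. As $P_{R_1}(y)\subset\Pi_\rho(B_{R_1}A_0)$, we get $\PP(x)\in\Int\Pi_\rho(A_2)$ for $A_2=B_{R_1}A_0$. The case of general $r$ follows by convexity.

(3) Condition (M1) is clear, and (M2) follows from (1) with $A_1=A_2$ and $y=x$. To check (M3$'$), suppose that $1\in[a,b]$ and that $\psi$ is positive at $ax$ and $bx$. Then $\Pos(\psi)$ contains a point of $aA$ and a point of $aA'$. A geodesic joining these two points contains an element $a'$ within a distance $t=t(A,A')$ of $a$. In the same way, some $b'$ within $t$ of $b$ lies on a geodesic with both endpoints in $\Pos(\psi)$.

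Choose an endpoint $c$ of the first geodesic and an endpoint $c'\neq c$ of the second. The geodesic $[a',b']$ passes within $t+2\delta$ of $1$. The other three sides of the quadrilateral $(a',c,c',b')$ lie on geodesics with both endpoints in $\Pos(\psi)$. So one of these geodesics meets $B_{t+4\delta}$. We conclude by (H2) and \eqref{eq:cap}, applied with the set $A_2$.
\end{proof}

\subsection{Cocompactness}

\begin{lemma}\label{lem:cocompact}
Let $x$ be an $R$-Morse vector for a representation over any ordered field, and let $R'=d(R+2\delta+1)$. Then $K(x)$ is an open convex cone, and $K(x)=\bigcup_{g}gK_{R'}(x)$.
\end{lemma}

\begin{proof}
Write $K_r=K_r(x)$. By (M2) we have $K_r\subset\Int K_{r+R}$, so $K(x)$ is open.

Let $y\in aK_r$, $y'\in bK_r$ and $k\in[a,b]$. A form that is positive at $y$ and $y'$ is positive at $a'x$ and $b'x$ for some $a'\in aB_r$ and $b'\in bB_r$. Some $k'\in[a',b']$ lies within $r+2\delta$ of $k$. By (M3), the form is positive somewhere on $k'K_R\subset kK_{r+R+2\delta}$. By separation, $[y,y']$ meets $kK_{r+R+2\delta}$.

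Write $[a,b]=(k_0,\dots,k_n)$, and suppose $n\geq1$. Choose $z_i\in[y,y']\cap k_iK_{r+R+2\delta}$, with $z_0=y$ and $z_n=y'$. The segments $[z_i,z_{i+1}]$ cover $[y,y']$, and each lies in $k_iK_{r+R+2\delta+1}$. If $n=0$, then $[y,y']\subset aK_r$. So a segment with endpoints in $\Gamma K_r$ lies in $\Gamma K_{r+R+2\delta+1}$. By Carath\'eodory's theorem, each element of $K(x)$ is a positive combination of at most $d$ vectors of $\Gamma x$, and the claim follows by induction.
\end{proof}

\subsection{A local-to-global principle}

\begin{proposition}\label{prop:local}
For every $R$ there is $N$ with the following property. Let $\rho\colon\Gamma\to\SL(d,\R)$ be irreducible and let $x\in\R^d$. Suppose that some linear form $\varphi$ is positive on $B_Nx$, that \textup{(M2)} holds, and that \textup{(M3)} holds for $a,b\in B_N$. Then $\rho\in\T$.
\end{proposition}

\begin{proof}
Set $r=R+2\delta$, $r'=r+R$, $l=r'+2\delta+1$, $Q=l+r'$ and $N=2l+r'+2\delta$. Write $K_j=K_j(x)$. We have $0\notin K_{r'}$ and $K_r\subset\Int K_{r'}$. We record two facts.
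\begin{enumerate}[label=(\alph*)]
\item A non-zero form that is non-negative somewhere on $gK_r$ is positive somewhere on $gK_{r'}$.
\item Let $k\in[a,b]$ be at distance between $l$ and $2l$ from each of $a$ and $b$. A form that is positive somewhere on $aK_{r'}$ and somewhere on $bK_{r'}$ is positive somewhere on $kK_r$.
\end{enumerate}
The first is clear. In the second, the form is positive at $a'x$ and $b'x$ for some $a'\in aB_{r'}$ and $b'\in bB_{r'}$. As $l>r'+2\delta$, some $k'\in[a',b']$ lies within $2\delta$ of $k$. Both $a'$ and $b'$ are within $N$ of $k'$, so $[a'x,b'x]$ meets $k'K_R\subset kK_r$.

\smallskip
\textbf{Step 1: Zeros of a form are not far apart.}
Let $(k_0,\dots,k_n)$ be a word geodesic with $n\geq2$. Let $\psi$ be a form that is positive on $k_jK_r$ for $0<j<n$, and that vanishes somewhere on $k_0K_r$ and somewhere on $k_nK_r$. We claim that $n<2l$.

Otherwise choose indices $0=j_0<\dots<j_q=n$, with $q\geq2$ and all gaps between $l$ and $2l$, and put $h_i=k_{j_i}$. The space $\ker\psi$ has dimension $d-1\geq2$ and meets the interiors of $h_0K_{r'}$ and $h_qK_{r'}$. So it contains independent vectors $y\in h_0K_{r'}$ and $y'\in h_qK_{r'}$. Choose a form $\theta$ with $\theta(y)=\theta(y')=1$, and let
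\[t=\min_{0<i<q}\ \max_{h_iK_r}\ \theta/\psi .\]
The form $\theta-t\psi$ is positive at $y$ and $y'$, and is non-negative somewhere on $h_iK_r$ for each $0<i<q$. By (a) it is positive somewhere on every $h_iK_{r'}$. By (b) it is then positive somewhere on $h_iK_r$ for each $0<i<q$. This contradicts the choice of $t$.

\smallskip
\textbf{Step 2: Half-spaces are quasi-convex.}
For a form $\psi$, let $E_\psi=\{g:\psi(gx)>0\}$. We claim that a word geodesic $(k_0,\dots,k_n)$ with endpoints in $E_\psi$ stays within $Q$ of $E_\psi$.

Call an index $j$ bad if $\psi<0$ on $k_jK_r$, and good otherwise. The indices $0$ and $n$ are good. Let $i$ and $j\geq i+2$ be consecutive good indices. The convex set $k_iK_r$ contains a point where $\psi\geq0$, and the point $k_{i+1}x$ where $\psi<0$. So it contains a zero of $\psi$, and likewise so does $k_jK_r$. Step~1, applied to $-\psi$, gives $j-i<2l$. Thus every index is within $l$ of a good one, and the claim follows from (a).

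\smallskip
\textbf{Step 3: The vector $x$ is Morse.}
Suppose that $K(x)\cup\{0\}=\R^d$. Then some $K_n$ contains a basis and its negative, so every element of $\Gamma$ is within $n$ of $E_{-\varphi}$. Take a geodesic through $1$ whose endpoints are at distance more than $n+2\delta$ from $1$, and move each endpoint by at most $n$ into $E_{-\varphi}$. A geodesic between the new endpoints meets $B_{2\delta}$. By Step~2, $E_{-\varphi}$ meets $B_{Q+2\delta}\subset B_N$, contrary to the choice of $\varphi$.

So the closure of $K(x)$ is an invariant convex cone different from $\R^d$. By irreducibility it contains no line. As $K(x)$ is open by (M2), the set $\Omega=\PP(K(x))$ is an invariant open properly convex set, and (M1) holds. Step~2 gives (M3$'$) with constant $Q$. Hence $x$ is $Q$-Morse, and $\Gamma$ acts cocompactly on $\Omega$ by Lemma~\ref{lem:cocompact}.

\smallskip
\textbf{Step 4: The action is proper.}
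Let $G_t=\{g:d_\Omega(x,gx)\leq t\}$. Balls in $\Omega$ are compact, so for every $t$ there is a finite set $F$ with $G_t\subset FG_1$. Taking inverses, we get $G_t\subset G_1F^{-1}$. Thus all the sets $G_t$ with $t\geq1$ have the same accumulation set in $\partial\Gamma$. This set is invariant, because each $gG_1$ lies in some $G_t$.

If $G_1$ is infinite, its accumulation set is all of $\partial\Gamma$ by (H3). Then every $k\in\Gamma$ lies within $2\delta$ of a geodesic $[a,b]$ with $a,b\in G_1$. The segment $[ax,bx]$ lies in the unit ball about $x$ and meets $kK_{Q+2\delta}$. So the orbit of $x$ is bounded, which contradicts cocompactness. Hence every $G_t$ is finite. As $\Gamma$ is torsion-free, $\rho$ is discrete and faithful.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A} and Lemma~\ref{lem:B}}\label{ss:proofA}
For each $R$, Proposition~\ref{prop:local} is a first-order sentence, so it holds over $\F$ with $\T_\F$ in place of $\T$. This proves (2)$\Rightarrow$(1).

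Conversely, let $\rho\in\T_\F$. By transfer, $\rho$ is irreducible and has a standard Radon point. Let $x$ lift any Radon point of $\rho$. For $\gamma\neq1$, let $\varphi_\gamma$ be a form with kernel $H_\gamma$. For fixed $\gamma$ and $g$, the inequality $\varphi_\gamma(x)\varphi_\gamma(gx)>0$ holds for all real Radon points of the same type, so it holds over $\F$. After changing signs, all the forms $\varphi_\gamma$ are positive on $K(x)$. This gives (M1).

The constant in Proposition~\ref{prop:radon}(3) depends only on the type. Therefore (M2), and (M3) for each pair $(a,b)$, transfer to $\F$ with that constant. So $x$ is Morse, which proves (1)$\Rightarrow$(2).

Set $\Omega_\rho=\PP(K(x))$. It is open and convex by Lemma~\ref{lem:cocompact}. The span of the forms $\varphi_\gamma$ is invariant, so it is the whole dual space. Hence $\Omega_\rho$ lies in a simplex and is properly convex.

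Parts (1) and (2) of Proposition~\ref{prop:radon} transfer as well. By (2), every $y\in K(x)$ satisfies $\PP(y)\in\Int\Pi_\rho(A_1)$ for some finite $A_1$. By (1), every Radon point of $\rho$ then lies in $\PP(K(y))$. Taking $y=x$ shows that $\Omega_\rho$ does not depend on the choice of Radon point. It is the convex hull of all Radon points, and in this sense it is canonical. For general $y$ we get $\PP(K(y))=\Omega_\rho$, so $\Omega_\rho$ has no proper non-empty invariant convex subset. For $\F=\R$ this set is the original $\Omega_\rho$, because the orbit of $\PP(x)$ accumulates on the whole boundary.

Finally, take the Radon point to be standard. There are finitely many standard types, so the Morse constant depends only on $(\Gamma,S)$. Lemma~\ref{lem:cocompact} now provides the integer $R$ of Theorem~\ref{thm:A}. By Proposition~\ref{prop:radon}(2), Lemma~\ref{lem:count} applies to real standard Radon points with $r_0=R$. Its conclusion is a first-order sentence for each $r$, and this gives Lemma~\ref{lem:B}.\qed

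\section{Metric consequences}\label{s:metric}

\subsection{Bounded backtracking and proof of Theorem~\ref{thm:C}}\label{ss:proofC}

\begin{lemma}\label{lem:hyp}
Let $x$ be an $R$-Morse vector over $\R$ or over a non-Archimedean ordered valued field, and suppose that $\Omega=\PP(K(x))$ is properly convex. Let $D$ be the supremum of $d_\Omega(x,\cdot)$ on $P_{R'}(x)$, with $R'$ as in Lemma~\ref{lem:cocompact}. Then $(\Omega,d_\Omega)$ is $12D$-hyperbolic, and
\[d_\Omega(ax,kx)+d_\Omega(kx,bx)\leq d_\Omega(ax,bx)+2D\qquad\text{for } k\in[a,b].\]
\end{lemma}

\begin{proof}
The inequality follows from (M3) and additivity on segments. Write $(a|b)_g$ for the Gromov product of $ax$ and $bx$ at $gx$, so that $(a|b)_k\leq D$ for $k\in[a,b]$. Let $m_g(a,b)=\min_{k\in[a,b]}d_\Omega(gx,kx)$. The Gromov product is $1$-Lipschitz in each of its three arguments, so $(a|b)_g\leq m_g(a,b)+D$.

Choose $k\in[a,b]$ within $\delta+1\leq R'$ of both $[a,g]$ and $[g,b]$. Then $(a|g)_k\leq2D$ and $(b|g)_k\leq2D$, so
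\[(a|b)_g\geq d_\Omega(gx,kx)-4D\geq m_g(a,b)-4D.\]
Thinness of triangles in $\Gamma$ gives $m_g(a,b)\geq\min\{m_g(a,h),m_g(h,b)\}-D$ for every $h$. Hence the orbit of $x$ is $6D$-hyperbolic. By Lemma~\ref{lem:cocompact}, every point of $\Omega$ is within $D$ of the orbit, so $\Omega$ is $12D$-hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $x$ lift a standard Radon point. Parts (1) and (2) follow from Theorem~\ref{thm:A}, Lemma~\ref{lem:cover}(2) and Lemma~\ref{lem:hyp}. Changing the base point from $x$ to $o$ adds at most $6\,d_\Omega(x,o)$ to the constant in (2).

For (3), apply Proposition~\ref{prop:lines} to the set $A_2$ of Proposition~\ref{prop:radon}(2), with $\eta=\sigma(\gamma^-,\gamma^+)$. By transfer, the line through $\xi_\rho(\gamma^-)$ and $\xi_\rho(\gamma^+)$ meets $\Omega$. Let $z\in K(x)$ lift a point of the intersection. Then $z$ is a sum of eigenvectors for $\mu_1$ and $\mu_d$, so
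\[\gamma^{j+1}z+\mu_1\mu_d\,\gamma^{j-1}z=(\mu_1+\mu_d)\,\gamma^jz\qquad\text{for all } j\in\mathbb Z .\]
Apply a form that is positive on $K(x)$, with $j=0$ and $j=1$. Since $\mu_1>\mu_d>0$, we have $|\mu_1+\mu_d|=|\mu_1|$. We obtain $\beta(\gamma z,z)\leq|\mu_1|$ and $\beta(z,\gamma z)\leq|\mu_d|^{-1}$. Conversely, the forms $\varphi_\gamma$ and $\varphi_{\gamma^{-1}}$ show that $\beta(\gamma y,y)\geq|\mu_1|$ and $\beta(y,\gamma y)\geq|\mu_d|^{-1}$ for every $y\in K(x)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}\label{ss:proofD}
Let $\lambda=\lambda(\rho,o)$. Since $\Gamma$ is not cyclic, $\lambda\geq\mu$. Let $x\in\Cc_\rho$ lift a standard Radon point. It suffices to show that
\begin{equation}\label{eq:near}
d_\Omega(o,x)=O(\lambda).
\end{equation}
Indeed, we then have $\lambda(\rho,x)=O(\lambda)$. By convexity of balls, the constant $D$ of Lemma~\ref{lem:hyp} is $O(\lambda)$, and both assertions follow.

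Lift $o$ to $\Cc_\rho$ and consider the norm $\|v\|_o=\min\{t:-to\leq v\leq to\}$. The operator norms of $\rho(s)$ and $\rho(s)^{-1}$ are $\beta(so,o)$ and $\beta(o,so)$. Both are at least $1$ because $\det\rho(s)=1$, so both are at most $e^\lambda$. By John's theorem we may conjugate $\rho$ so that $\|v\|_o\leq\|v\|\leq\sqrt d\,\|v\|_o$, where $\|\cdot\|$ is the Euclidean norm. Then $\|\rho(s)\|\leq\sqrt d\,e^\lambda$.

Let $\Delta(\rho)$ be the maximum of $|\det(v_1,\dots,v_d)|$ over unit vectors $v_i$ that lift points of $\xi_\rho(A_0)$. This is a positive continuous semi-algebraic function on the closed semi-algebraic set $\T$. By \cite[Proposition~2.6.2]{BCR}, its reciprocal is bounded by a polynomial in the norm of $\rho$. So $\log(1/\Delta(\rho))=O(\lambda)$.

Choose $v_i\in\overline{\Cc_\rho}$ that realize the maximum, and let $y=\sum v_i$. Then $y\leq d\cdot o$, and Cramer's rule gives $o\leq(\sqrt d/\Delta(\rho))\,y$. Thus $d_\Omega(o,y)=O(\lambda)$, and hence $\lambda(\rho,y)=O(\lambda)$. Moreover $\PP(y)\in\Int\Pi_\rho(A_0)$, so $x\in K_{R_1}(y)$ for a uniform $R_1$, by Proposition~\ref{prop:radon}(1). This proves \eqref{eq:near}.\qed

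\begin{example}[The linear bound is optimal]\label{ex:sharp}
We use the classical bulging deformation. Split a closed surface group as $\Gamma_1*_{\langle\gamma\rangle}\Gamma_2$ along a separating simple curve. Let $\rho_0$ be a Fuchsian representation preserving $\{x_2^2<x_1x_3,\ x_1>0\}$, with $\rho_0(\gamma)$ diagonal and with the limit set of $\Gamma_2$ in $\{x_2\geq0\}$. Let $\rho_t\in\T$ be obtained by conjugating $\rho_0|_{\Gamma_2}$ by $\diag(1,e^t,1)$, and let $t\to\infty$.

A fixed triangle spanned by limit points of $\Gamma_1$ lies in every $\overline{\Omega_{\rho_t}}$. By \eqref{eq:orthant}, its barycentre $o$ satisfies $\lambda(\rho_t,o)=O(t)$. By continuity in $t$, the closed cone contains $e_1$, $e_3$ and $(p_1,e^tp_2,p_3)$, where $p$ is an attracting point of $\rho_0(\Gamma_2)$ with all $p_i>0$. It is contained in $\{x_1\geq0,\ x_3\geq0,\ ux_1+2x_2+x_3/u\geq0\}$, where $u>0$ and the last inequality comes from the tangent line at an attracting point of $\Gamma_1$.

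Consider the points $(e^{-a},1,e^{-b})$ with $0\leq a,b\leq t/2$. There the barycentric coordinates of these inner and outer triangles agree with $(x_1,x_2,x_3)$ up to scaling each coordinate and up to bounded factors. So on these points the Hilbert metric differs by $O(1)$ from a fixed norm in $(a,b)$. The hyperbolicity constant of $\Omega_{\rho_t}$ therefore grows at least linearly in $t$.
\end{example}

\subsection{Proof of Corollary~\ref{cor:E}}\label{ss:proofE}
The four-point condition passes to ultralimits, so (1) follows from Theorem~\ref{thm:D}.

For (2), first let $f_n(g)=d_{\Omega_n}(o_n,go_n)/\lambda_n$. By Theorem~\ref{thm:D} there is $C'$, independent of $n$, such that
\[0\leq f_n(g)+f_n(h)-f_n(gh)\leq C'\qquad\text{whenever }|gh|=|g|+|h|.\]
The same holds for $f$. Cutting a geodesic word for $g$ into $\lceil|g|/r\rceil$ subwords of length at most $r$, we get
\[\sup_{g\neq1}\frac{|f_n(g)-f(g)|}{|g|}\leq\max_{B_r}|f_n-f|+\frac{C'}{r}.\]
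Now let $n\to\infty$ and then $r\to\infty$.

For translation lengths, note that every subsequence has a further subsequence along which $d_{\Omega_n}(o_n,go_n)/\lambda_n$ converges for all $g$. Apply the first case to the powers $g^j$, divide by $j$, and let $j\to\infty$. This shows that $\ell_{\rho_n}(g)/(\lambda_n|g|)$ converges uniformly along the further subsequence. Its limit must be $f(g)/|g|$, and the claim follows.\qed

\begin{thebibliography}{FTWZ}

\bibitem[Ale]{Ale} D. Alessandrini, \emph{A compactification for the spaces of convex projective structures on manifolds}, arXiv:0801.0165.

\bibitem[BR]{BR} S. Basu and M.-F. Roy, \emph{Bounding the radii of balls meeting every connected component of semi-algebraic sets}, J. Symbolic Comput. 45 (2010), 1270--1279; arXiv:0911.1340.

\bibitem[Ben04]{Ben1} Y. Benoist, \emph{Convexes divisibles I}, in: Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004, 339--374.

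\bibitem[Ben05]{Ben3} Y. Benoist, \emph{Convexes divisibles III}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 793--832.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bru]{Bru} G. Brumfiel, \emph{The real spectrum compactification of Teichm\"uller space}, Contemp. Math. 74 (1988), 51--75.

\bibitem[BIPP19]{BIPP2} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, arXiv:1902.07680.

\bibitem[BIPP23]{BIPP} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{The real spectrum compactification of character varieties}, arXiv:2311.01892.

\bibitem[CR]{CR} S. Cantrell and E. Reyes, \emph{Manhattan geodesics and the boundary of the space of metric structures on hyperbolic groups}, arXiv:2210.07136.

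\bibitem[CLT]{CLT} D. Cooper, D. Long and S. Tillmann, \emph{On convex projective manifolds and cusps}, Adv. Math. 277 (2015), 181--251.

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[CM]{CM} M. Crampon and L. Marquis, \emph{Un lemme de Kazhdan--Margulis--Zassenhaus pour les g\'eom\'etries de Hilbert}, arXiv:1106.3156.

\bibitem[Fla]{Fla} X. Flamm, \emph{Characterizing Hitchin representations over real closed fields}, preprint.

\bibitem[FP]{FP} X. Flamm and A. Parreau, \emph{Non-Archimedean Hilbert geometry and degenerations of real Hilbert geometries}, arXiv:2503.22671.

\bibitem[FTWZ]{FTWZ} X. Flamm, N. Tholozan, T. Wang and T. Zhang, \emph{Positive representations over real closed fields}, arXiv:2601.05102.

\bibitem[Flo]{Flo} W. Floyd, \emph{Group completions and limit sets of Kleinian groups}, Invent. Math. 57 (1980), 205--218.

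\bibitem[GJLL]{GJLL} D. Gaboriau, A. Jaeger, G. Levitt and M. Lustig, \emph{An index for counting fixed points of automorphisms of free groups}, Duke Math. J. 93 (1998), 425--452.

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{Morse actions of discrete groups on symmetric spaces}, arXiv:1403.7671.

\bibitem[Nie]{Nie} X. Nie, \emph{On the Hilbert geometry of simplicial Tits sets}, Ann. Inst. Fourier 65 (2015), 1005--1030.

\bibitem[Par]{Par} A. Parreau, \emph{Invariant weakly convex cocompact subspaces for surface groups in $A_2$-buildings}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[Rei23]{Rei1} C. Reid, \emph{Limits of convex projective surfaces and Finsler metrics}, arXiv:2309.10290.

\bibitem[Rei25]{Rei2} C. Reid, \emph{Boundary currents of Hitchin components}, arXiv:2504.12294.

\bibitem[Vey]{Vey} J. Vey, \emph{Sur les automorphismes affines des ouverts convexes saillants}, Ann. Scuola Norm. Sup. Pisa 24 (1970), 641--665.

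\end{thebibliography}

\end{document}
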